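\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbf G}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A hybrid sup-norm bound for Maass forms of minimal type}
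\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Maass form of minimal type on $\PGL_2(\A_\Q)$, with conductor $C$ and archimedean parameter $T$. Hu, Nelson and Saha proved that $\|\phi\|_\infty\ll_\eps C^{5/32+\eps}T^{1/2+\eps}$, and that the Ramanujan conjecture gives $C^{1/8+\eps}T^{1/2+\eps}$. We prove unconditionally that $\|\phi\|_\infty\ll_\eps C^{1/8+\eps}T^{1/2-1/68+\eps}$. The exponent of $C$ is optimal, and the exponent of $T$ is at the same time smaller than that of the local bound. The saving in $T$ comes from cancellation in a sum over pairs of matrices of equal determinant, which we obtain from triality and van der Corput's method.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_\Q)$ of conductor $C=N^4$, where $N$ is odd and $\pi_p$ is supercuspidal for all $p\mid N$. Hu, Nelson and Saha \cite{HNS} singled out the forms $\phi=\otimes_v\phi_v\in\pi$ of \emph{minimal type}. For such a form, $\phi_\infty$ has lowest non-negative weight, $\phi_p$ is spherical for $p\nmid N$, and for $p\mid N$ the vector $\phi_p$ transforms by a character from which $\pi_p$ is compactly induced. We recall the details in Section \ref{s:setup}, and we always normalize $\|\phi\|_2=1$.

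If $\phi$ is holomorphic of weight $k$, then $\|\phi\|_\infty=C^{1/8}k^{1/4}(Ck)^{o(1)}$ by \cite[Theorem 4.4]{HNS}. This paper concerns the remaining case, where $\phi$ is a Maass form with spectral parameter $t$. Put $T=1+|t|$. The same theorem gives
\begin{equation}\label{e:HNS}
C^{\frac18-\eps}T^{\frac16-\eps}\ll_\eps\|\phi\|_\infty\ll_\eps C^{\frac18+\eps}T^{\frac12+\eps}\min\bigl(C^{\frac{\delta_\pi}2}T^{\delta_\pi},\,C^{\frac1{32}}\bigr),
\end{equation}
where $\delta_\pi$ is an exponent towards the Ramanujan conjecture. Even if $\delta_\pi=0$, the factor $T^{1/2}$ is only the local bound.

\subsection{The sup-norm problem in the hybrid aspect}
Iwaniec and Sarnak \cite{IS} used amplification to replace $T^{1/2}$ by $T^{5/12+\eps}$. Hybrid versions for newforms were proved by Templier \cite{Te} for squarefree level and by Assing and Toma \cite{AT} in the depth aspect. For forms of minimal type, amplification leads to the conductor exponent $1/6$, as Saha \cite{Sa} showed on compact quotients.

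Stronger level exponents come from the fourth moment method of Steiner \cite{St1} and Khayutin--Steiner \cite{KS}. For newforms of squarefree level $q$, Khayutin, Nelson and Steiner \cite{KNS} obtained $O_{T,\eps}(q^{1/4+\eps})$, and Steiner \cite{St3} obtained the hybrid bound $O_\eps(q^{1/4+\eps}T^{3/4+\eps})$. Here the dependence on $T$ is weaker than the local bound.

For forms of minimal type, we show that one can have the optimal conductor exponent and a power saving in $T$ together.

\begin{theorem}\label{t:main}
Let $\phi$ be an $L^2$-normalized Maass form of minimal type. Then
\[
\|\phi\|_\infty\ll_\eps (CT)^\eps\min\Bigl(C^{\frac18}\,T^{\frac12-\frac1{68}},\ C^{\frac16}\,T^{\frac5{12}}\Bigr).
\]
\end{theorem}

The first bound is the main result. It is unconditional, it holds on the whole non-compact quotient, and its implied constant does not depend on the primes dividing $C$. It saves a power of $T$ over what \eqref{e:HNS} gives under the Ramanujan conjecture. The lower bound in \eqref{e:HNS} shows that the exponent $1/8$ cannot be reduced. The second bound is the better one when $C<T^{28/17}$. It follows from standard amplification, and we include it so that the theorem also has the strength of \cite{IS} for bounded $C$.

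\subsection{Pairs of matrices with equal determinant}
We start from the form of the fourth moment method due to Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM}, which uses the Rankin--Selberg functional equation in place of a theta kernel. It leads to a sum over pairs $(\gamma_1,\gamma_2)$ in an order of index $N^2$ in $M_2(\Z)$, subject to $\det\gamma_1=\det\gamma_2$. Estimating this sum by counting, as is done in the works cited above, gives $C^{1/8+\eps}T^{1/2+\eps}$. To go further we need cancellation, uniformly in $N$.

The pairs are distributed among about $N^2$ lattices, on each of which the character attached to the minimal vectors is constant. After rescaling, each of these is an \emph{even unimodular lattice of signature $(4,4)$}. The level thus disappears, and we are left with an oscillatory sum over the isotropic vectors of such a lattice. We cover these vectors by isotropic sublattices of rank four. By triality, the sublattices through a given vector are themselves parametrized by a lattice of rank four, so Poisson summation shows that the covering is nearly uniform. On each sublattice we then apply a third derivative test in four variables.

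\subsection{Further remarks}
One expects the lower bound in \eqref{e:HNS} to be the true size of $\|\phi\|_\infty$. We do not prove this, nor the weaker estimate $C^{1/8+\eps}T^{5/12+\eps}$. We use no cancellation between the different unimodular lattices, and the exponent $1/68$ reflects the limited strength of the third derivative test and some losses in the covering and smoothing.

\subsection*{Notations}
We write $\|\cdot\|$ for Euclidean norms, including the Frobenius norm on matrices, and $|\gamma|_\op$ for the operator norm. For $\gamma\in\GL_2(\R)$ put
\[
d(\gamma)=\log\bigl(|\gamma|_\op^2/|\det\gamma|\bigr).
\]
If $\det\gamma>0$, this is the hyperbolic distance from $i$ to $\gamma i$. The successive minima of a lattice $\LL$ are $\lambda_1(\LL)\le\lambda_2(\LL)\le\cdots$. We freely use Minkowski's theorems, reduced bases, and the relation $\lambda_4(\LL)\lambda_1(\LL^*)\asymp1$ in rank four. Implied constants may depend on $\eps$, whose value may vary.

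\section{Unimodular lattices of signature $(4,4)$}

This section and the next involve no automorphic forms.

\subsection{Preliminaries on triality}
Let $V=M_2(\R)^2$ and $Q(\gamma_1,\gamma_2)=\det\gamma_1-\det\gamma_2$. We call a lattice $\Lambda\subset V$ \emph{unimodular} if it has covolume $1$ and $Q(\Lambda)\subset\Z$. Its \emph{height} is
\[
H=H(\Lambda)=\#\{v\in\Lambda:\|v\|\le1\}\ge1.
\]
Covering by small balls shows that any ball of radius $O(1)$ contains $O(H)$ points of $\Lambda$, and that $H\ll_c\#\{v\in\Lambda:\|v\|\le c\}$ for $c>0$.

We recall some standard facts; see \cite[Ch.~III--IV]{Ch}. The simply connected Chevalley group $\G$ of type $D_4$ has three real representations $V_1,V_2,V_3$ of dimension $8$. The weights of $V_1$ are $\pm e_1,\dots,\pm e_4$. Those of $V_2$ and $V_3$ are $\frac12(\pm e_1\pm\dots\pm e_4)$, with an even and an odd number of minus signs respectively. Each $V_i$ has a basis of weight vectors, spanning a $\G(\Z)$-stable lattice $L_i$, in which the invariant quadratic form is $x_1y_1+\dots+x_4y_4$. The norms making these bases orthonormal are invariant under a maximal compact subgroup $\mathbf K$. We identify $(V_1,L_1)$ with $(V,M_2(\Z)^2)$.

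There is an invariant trilinear form on $V_1\times V_2\times V_3$ whose value on a triple of basis vectors is $\pm1$ if the weights add up to zero, and $0$ otherwise. For $\{i,j,k\}=\{1,2,3\}$ it defines a product $V_i\times V_j\to V_k$ with $x\cdot y=y\cdot x$. For a nonzero isotropic $x\in V_i$, put
\[
V_j(x)=\{y\in V_j:x\cdot y=0\}.
\]
These spaces make up one of the two families of maximal isotropic subspaces of $V_j$. Both $\mathbf K$ on real isotropic lines and $\G(\Z)$ on rational isotropic lines act transitively, and a single Siegel set covers $\G(\R)/\G(\Z)$; see \cite[\S8]{Ste} and \cite{Bo}.

Every unimodular $\Lambda$ is isomorphic to $L_1$ as a quadratic lattice \cite[Ch.~V]{Se}. The orthogonal group of $L_1$ contains reflections in vectors with $Q=1$ and with $Q=-1$, so it meets every component of $\mathrm O(V)$. Hence $\Lambda=gL_1$ for some $g\in\G(\R)$. We put $\Lambda_i=gL_i$ and $\Lambda_j(x)=\Lambda_j\cap V_j(x)$.

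\begin{lemma}\label{l:triality}
Let $x\in\Lambda_i$ be primitive and isotropic. Then $\Lambda_j(x)$ has covolume $\|x\|^2$, and its Euclidean dual is isometric to $\|x\|^{-1}\Lambda_k(x)$. In particular,
\begin{gather}
\lambda_4(\Lambda_j(x))\asymp\|x\|/\lambda_1(\Lambda_k(x)),\qquad\lambda_1(\Lambda_k(x))\ll\|x\|^{1/2},\label{e:minima}\\
\#\{y\in\Lambda_j(x):\|y\|\le P\}\ll\|x\|^{-2}\bigl(P+\|x\|/\lambda_1(\Lambda_k)\bigr)^4.\label{e:plane}
\end{gather}
\end{lemma}

\begin{proof}
Let $x_0\in L_i$ be the basis vector of highest weight $\omega$. From the list of weights, $V_j(x_0)$ is spanned by four basis vectors whose weights add up to $2\omega$. Multiplication by $x_0$ sends the other four, up to sign, to the basis vectors of $V_k(x_0)$.

After multiplying $g$ on the right by an element of $\G(\Z)$, we have $x=\pm gx_0$. Let $a$ be the torus component of $g$ in the Iwasawa decomposition. The Borel subgroup preserves $\R x_0$ and $V_j(x_0)$, so $\|x\|=a^\omega$ and $\covol\Lambda_j(x)=a^{2\omega}$.

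Transporting by $g$, we see that $y\mapsto x\cdot y$ induces a bijection $\Lambda_j/\Lambda_j(x)\to\Lambda_k(x)$. It multiplies the quotient norm by $\|x\|$, because $x\in\pm\|x\|\mathbf Kx_0$. Finally, the bilinear form on $V_j$ is unimodular on $\Lambda_j$ and has an orthogonal Gram matrix. It therefore identifies $\Lambda_j/\Lambda_j(x)$ isometrically with the dual of $\Lambda_j(x)$.
\end{proof}

\subsection{Counting isotropic vectors}
Let $n_i(P)$ be the number of nonzero isotropic vectors of norm at most $P$ in $\Lambda_i$.

\begin{lemma}\label{l:count}
We have $\lambda_1(\Lambda_1)\gg H^{-1}$ and
\[
n_1(P)\ll P^\eps(P^6+P^5H)\qquad(P\gg1).
\]
For $i=2,3$ we have $\lambda_1(\Lambda_i)\gg H^{-1/2}$ and
\[
n_i(P)\ll(1+P)^\eps(P^6+P^4H^2)\qquad(P>0).
\]
\end{lemma}

\begin{proof}
An element of a Siegel set is a bounded element times a torus element, so we may assume that $g$ lies in the torus. After relabelling coordinates, $\Lambda_i$ consists of the vectors $(x_j/a_j,\,a_jy_j)_{j\le4}$ with $x_j,y_j\in\Z$, where $a_1\ge\dots\ge a_4\ge1$. For $i=1$ we have $a_1a_2a_3a_4\asymp H$. The list of weights then gives $a_1\ll H^{1/2}$ for $i=2,3$. This proves the bounds for $\lambda_1$.

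We must count solutions of $\sum x_jy_j=0$ with $|x_j|\le Pa_j$ and $|y_j|\le P/a_j$. If $P<1$, all $y_j$ vanish and there are $O((Pa_1)^4)$ nonzero solutions. Let $P\ge1$. There are $O(P^4a_1a_2a_3a_4)$ solutions in which every $x_jy_j$ vanishes. In any other solution two of the $y_j$ are nonzero, which forces $a_3\le P$. Fix an index $l$ with $x_ly_l\ne0$. Each other pair $(x_j,y_j)$ takes $O(P\max(P,a_j))$ values, and the divisor bound leaves $O(P^\eps)$ values for $(x_l,y_l)$. Thus
\[
n_i(P)\ll P^\eps(P^6+P^5a_1+P^4a_1a_2a_3a_4),
\]
and both estimates follow.
\end{proof}

\begin{lemma}\label{l:thin}
Let $B\gg1$ and $0<\delta\le1$. The number of $(\gamma_1,\gamma_2)\in\Lambda$ with $\det\gamma_1=\det\gamma_2\ne0$, $B\le\|\gamma_j\|\le2B$ and $\min(1,d(\gamma_j))\le\delta$ for $j=1,2$ is
\[
\ll B^\eps(\delta^4B^6+\delta B^5H+B^3H).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:count} we may assume that $\delta$ is small. Identify the conformal and anticonformal parts of a matrix $\gamma$ with $\gamma^\pm\in\C$. Then $\det\gamma=|\gamma^+|^2-|\gamma^-|^2$, and the singular values are $\bigl||\gamma^+|\pm|\gamma^-|\bigr|$. By symmetry it suffices to treat positive determinants. In that case
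\[
|\gamma_j^+|\asymp B,\qquad\gamma_j^-\ll\delta B,\qquad|\gamma_1^+|-|\gamma_2^+|\ll\delta^2B.
\]
If $\delta B\le1$, this region is covered by $O(B^3)$ unit balls, and we are done.

Otherwise, take a set of $O(\delta^{-2})$ points that is $\delta^2$-dense in the unit circle. For one of these points $\zeta$ we have $\gamma_1^+-\zeta\gamma_2^+\ll\delta^2B$. Let $g_\zeta\in\mathrm O(V)$ multiply $\gamma_1^++\zeta\gamma_2^+$ by $\delta$, multiply $\gamma_1^+-\zeta\gamma_2^+$ by $\delta^{-1}$, and fix the $\gamma_j^-$. It takes our vector to an isotropic vector of norm $O(\delta B)$ in $g_\zeta\Lambda$. The preimage of the unit ball is covered by $O(\delta^{-2})$ unit balls, so $H(g_\zeta\Lambda)\ll\delta^{-2}H$. By Lemma \ref{l:count}, the count is $\ll B^\eps\delta^{-2}\bigl((\delta B)^6+(\delta B)^5\delta^{-2}H\bigr)$.
\end{proof}

\section{Oscillatory sums over isotropic vectors}

Throughout this section, $t\ge1$ is a real parameter.

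\subsection{A third derivative test}
On $\R^4=\C^2$ consider the symmetric trilinear form
\[
\mathcal C_0(x,y,z)=\Re(x_1y_1z_1+x_2y_2z_2).
\]
For a symmetric trilinear form $\mathcal C$ and $a\in\R^4$, let $M_a$ be the matrix of $\mathcal C(a,\cdot,\cdot)$, with singular values $\sigma_1(a),\dots,\sigma_4(a)$. The technique of the next two lemmas is familiar from the circle method for cubic forms; compare \cite{HB,RM}.

\begin{lemma}\label{l:singular}
There is an absolute $\eta>0$ such that, if $\|\mathcal C-\mathcal C_0\|\le\eta$ and $J\ge2$, then
\[
\int_{\|a\|\le J}\prod_{i=1}^4(1+\sigma_i(a))^{-1}\,da\ll(\log J)^2.
\]
\end{lemma}

\begin{proof}
By symmetry we may restrict to $a=(a_1,a_2)$ with $|a_2|\le|a_1|$. For $\zeta\in\C$ put $E(\zeta)=\mat{\Re\zeta}{-\Im\zeta}{-\Im\zeta}{-\Re\zeta}$, which has eigenvalues $\pm|\zeta|$. Then $M_a$ differs from $\mathrm{diag}(E(a_1),E(a_2))$ by a linear function of $a$ of norm $O(\eta)$. For small $\eta$, the upper left block has both singular values $\asymp|a_1|$. Write its Schur complement as $\nu I+E(\zeta)$ with $\nu\in\R$. Bounded unipotent matrices reduce $M_a$ to these two blocks, so
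\[
\prod_i(1+\sigma_i(a))\gg(1+|a_1|)^2(1+|\zeta|)\bigl(1+\bigl||\zeta|-|\nu|\bigr|\bigr).
\]
Fix $a_1$. The functions $\zeta-a_2$ and $\nu$ have derivative $O(\eta)$ on the disc $|a_2|\le|a_1|$. Hence $a_2\mapsto\zeta$ is bi-Lipschitz and $\nu$ is a $\frac12$-Lipschitz function of $\zeta$. Along each ray in the $\zeta$-plane, $|\zeta|-|\nu|$ increases at rate at least $\frac12$. In polar coordinates the $\zeta$-integral is therefore $O(\log J)$. The $a_1$-integral gives the second logarithm.
\end{proof}

\begin{lemma}\label{l:vdc}
Let $W\in C_c^\infty(\R^4)$, and let $F$ be smooth and real on a neighbourhood of the support of $W$, with $\|D^3F-\mathcal C_0\|\le\eta$ on that support. For every lattice $\LL\subset\R^4$ with $\lambda_4(\LL)\le1$,
\[
\sum_{x\in\LL}W(x)e^{itF(x)}\ll t^\eps\,\frac{t^{2/3}\lambda_4(\LL)^2+t^{-1/6}}{\covol\LL}.
\]
The estimate is uniform for $(W,F)$ in a compact family.
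\end{lemma}

\begin{proof}
Put $\rho=\max(\lambda_4(\LL),t^{-5/12})$ and $J=t^{-1/3}\rho^{-1}$. The trivial bound is $O(1/\covol\LL)$, and we must save $J^2t^{-\eps}$. So we may assume that $J$ is large. Suitable multiples of the vectors of a reduced basis span a sublattice $\rho\LL'\subset\LL$, with $\LL'$ in a fixed compact set of lattices. We treat each coset of $\rho\LL'$ separately.

Let $Y=cJ^2$ for a small constant $c$, and apply a smooth partition of unity at scale $\rho Y$. Since $t(\rho Y)^4\le1$, the remainder in the cubic Taylor expansion of $tF$ can be absorbed into the weight. It therefore suffices to prove
\[
S:=\sum_{n\in\LL'}W_0(n/Y)e^{ip(n)}\ll Y^3\log J.
\]
Here $W_0$ has bounded support and bounded derivatives, and $p$ is a cubic polynomial with $D^3p=J^{-3}\mathcal C$ and $\|\mathcal C-\mathcal C_0\|\le\eta$.

Van der Corput's inequality gives
\[
|S|^2\ll\frac{Y^4}{J^4}\sum_{a\in\LL',\ \|a\|\le J}|S_a|,
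\]
where $S_a$ is a sum of the same kind with phase $p(n+a)-p(n)$. Expand $|S_a|^2$, and let $b\ll Y$ be the difference of the two variables. The phase becomes linear in $n$, with frequency $J^{-3}M_ab=O(c)$. For small $c$, Poisson summation gives
\begin{align*}
|S_a|^2&\ll Y^4\sum_{b\in\LL',\ \|b\|\ll Y}\Bigl(1+\frac{\|M_ab\|}J\Bigr)^{-8}\\
&\ll Y^4\prod_i\min\Bigl(Y,\frac J{\sigma_i(a)}\Bigr)\ll Y^4\prod_i\frac{J^2}{(1+\sigma_i(a))^2}.
\end{align*}
Here we compared the sum with an integral and used $\sigma_i(a)\ll J$. The $\sigma_i$ are Lipschitz functions, so Lemma \ref{l:singular} gives $\sum_a|S_a|\ll Y^2J^4(\log J)^2$. Hence $|S|^2\ll Y^6(\log J)^2$.
\end{proof}

\subsection{Regular vectors}
Define a function on $V$, homogeneous of degree zero, by
\[
\Psi(\gamma_1,\gamma_2)=2\log|\gamma_1|_\op-2\log|\gamma_2|_\op.
\]
It is smooth where each $\gamma_j$ has distinct singular values. If $\det\gamma_1=\det\gamma_2\neq0$, it equals $d(\gamma_1)-d(\gamma_2)$.

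\begin{definition}
A nonzero isotropic $v\in V$ is \emph{regular} if $\Psi$ is smooth near $v$ and there are a nonzero $s\in V_2(v)$ and a linear isomorphism $\iota:\R^4\to V_1(s)$ such that
\begin{equation}\label{e:regular}
\|D^3(\Psi\circ\iota)(\iota^{-1}v)-\mathcal C_0\|<\eta.
\end{equation}
\end{definition}

\begin{lemma}\label{l:regular}
There is an absolute $r_0\ge3$ such that every isotropic $(\gamma_1,\gamma_2)$ with $d(\gamma_1),d(\gamma_2)\in[r_0,r_0+1]$ is regular.
\end{lemma}

\begin{proof}
The set of regular vectors is invariant under scaling. It is open in the isotropic cone, as one sees by translating $(v,s,\iota)$ by elements of $\G(\R)$ near the identity. After scaling, the vectors in question lie within $O(e^{-r_0})$ of the compact set
\[
\det\gamma_1=\det\gamma_2=0,\qquad|\gamma_1|_\op=1,\qquad\tfrac12\le|\gamma_2|_\op\le2.
\]
So it suffices to show that every $v$ in this set is regular.

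Each $\gamma_j$ lies in two planes $X_j$ of singular matrices, obtained by fixing the kernel or the image. The space $X_1\oplus X_2$ is maximal isotropic. The two choices of $X_1$ give spaces meeting in dimension three, hence in different families. So we can arrange that $X_1\oplus X_2=V_1(s)$ with $s\in V_2$. On $X_j$ the operator norm is Euclidean. Identify $X_j$ with $\C$ by a similarity taking $\gamma_j$ to $1$. Then
\[
\Psi=2\Re\log z_1-2\Re\log z_2+\text{const}.
\]
Rescaling $z_1$ and $z_2$ by real constants turns the third derivative at $(1,1)$ into $\mathcal C_0$.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{p:main}
Fix $W\in C_c^\infty(V\setminus\{0\})$ such that every isotropic vector in its support is regular. For every unimodular $\Lambda$ and $1\le B\ll t^{26/51}$,
\[
S(B):=\sum_{v\in\Lambda,\ Q(v)=0}W(v/B)e^{it\Psi(v)}\ll_W B^4t^{\frac{16}{17}+\eps}\bigl(1+t^{-\frac1{17}}H(\Lambda)\bigr).
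\]
\end{proposition}

\begin{proof}
Put $Z=t^{14/51}$. If $H^2>Z$, Lemma \ref{l:count} gives
\[
S(B)\ll t^\eps B^4H(B^2Z^{-1/2}+B)\ll B^4Ht^{15/17+\eps}.
\]
So assume $H^2\le Z$. Let $S^*(B)$ be the sum restricted to primitive vectors. There are $O(H)$ vectors of norm $O(1)$, and each has $O(BH)$ multiples of norm $O(B)$. Hence
\[
S(B)=\sum_{1\le e\le B}S^*(B/e)+O(BH^2),
\]
and it suffices to prove $S^*(B)\ll B^4t^{16/17+\eps}$.

\smallskip
\emph{Step 1: the covering.} Let $(v_0,s_0,\iota)$ satisfy \eqref{e:regular}. For isotropic $s$ near $s_0$ we can choose $\iota_s:\R^4\to V_1(s)$ near $\iota$, and then \eqref{e:regular} holds for all $v\in V_1(s)$ near $v_0$. Fix a non-negative $f\in C_c^\infty(V_2\setminus\{0\})$ supported in such a neighbourhood of $s_0$, with $f(s_0)=1$. The function $I(v)=\int_{V_2(v)}f$ on nonzero isotropic vectors is smooth, homogeneous of degree zero, and positive near $v_0$. By a partition of unity, we may assume that $W$ is supported in a sufficiently small neighbourhood of $v_0$. Choose $W_1\in C_c^\infty(V)$, supported near $v_0$, with $W_1(v)=W(v)\|v\|^2/I(v)$ for isotropic $v$.

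Let $v\in\Lambda$ be primitive and isotropic with $\|v\|\asymp B$. Poisson summation and Lemma \ref{l:triality} give
\[
\frac{\|v\|^2}{Z^4}\sum_{s\in\Lambda_2(v)}f(s/Z)=I(v)+O\Bigl(\sum_{0\ne s'\in\Lambda_3(v)}(1+Z\|s'\|/B)^{-20}\Bigr).
\]
Multiply by $W(v/B)e^{it\Psi(v)}/I(v)$ and sum over $v$. We obtain
\begin{equation}\label{e:cover}
S^*(B)=\frac{B^2}{Z^4}\sum_{\substack{s\in\Lambda_2\\\text{isotropic}}}f(s/Z)\,S_s+O(\mathcal E),
\end{equation}
where
\begin{align*}
S_s&=\sum_{v\in\Lambda_1(s)\text{ primitive}}W_1(v/B)e^{it\Psi(v)},\\
\mathcal E&=\sum_{0\ne s'\in\Lambda_3\text{ isotropic}}(1+Z\|s'\|/B)^{-20}\,\#\{v\in\Lambda_1(s'):\|v\|\ll B\}.
\end{align*}
From now on, $s\in\Lambda_2$ and $s'\in\Lambda_3$ denote \emph{primitive} isotropic vectors.

\smallskip
\emph{Step 2: the error term.} We have $\lambda_1(\Lambda_2)^{-1}\ll H^{1/2}\le Z$. By \eqref{e:plane}, the lattice $\Lambda_1(s')$ has $O(B^4\|s'\|^{-2}(1+Z\|s'\|/B)^4)$ vectors of norm $O(B)$. Summing dyadically with Lemma \ref{l:count}, we get
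\begin{align*}
\mathcal E&\ll B^4\sum_{e\ge1}\sum_{s'}\|s'\|^{-2}\Bigl(1+\frac{eZ\|s'\|}B\Bigr)^{-16}\\
&\ll t^\eps B^4\Bigl(\frac{B^4}{Z^4}+\frac{B^2H^2}{Z^2}\Bigr)\ll B^4t^{\frac{16}{17}+\eps}.
\end{align*}

\smallskip
\emph{Step 3: a single sublattice.} Suppose that a multiple of $s$ contributes to \eqref{e:cover}. Then $\|s\|\ll Z$, and $O(Z/\|s\|)$ multiples contribute. Write $\lambda_j(s)=\lambda_j(\Lambda_1(s))$. M\"obius inversion expresses $S_s$ through complete sums over the lattices $e\Lambda_1(s)$, $e\ge1$. If $e\lambda_4(s)\le cB$ for a small constant $c$, Lemma \ref{l:vdc} applies to $\iota_s^{-1}(eB^{-1}\Lambda_1(s))$ and bounds the complete sum by
\[
\ll t^\eps\frac{B^4}{e^4\|s\|^2}\Bigl(\frac{t^{2/3}e^2\lambda_4(s)^2}{B^2}+t^{-1/6}\Bigr).
\]
For larger $e$ the sum is empty unless $e\ll B/\lambda_1(s)\ll BH$. In that case its number of terms is
\[
\ll\prod_{j=1}^4\Bigl(1+\frac B{e\lambda_j(s)}\Bigr)\ll\frac{B\lambda_4(s)^3}{e\|s\|^2}.
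\]
By \eqref{e:minima}, $\lambda_4(s)\ll ZH^{1/2}\le t^{2/3}$. Summing over $e$ gives
\[
S_s\ll t^\eps\|s\|^{-2}\bigl(B^2t^{2/3}\lambda_4(s)^2+B^4t^{-1/6}\bigr).
\]
The first term of \eqref{e:cover} is therefore
\begin{equation}\label{e:twosums}
\ll t^\eps\Bigl(\frac{B^4t^{2/3}}{Z^3}\sum_{\|s\|\ll Z}\frac{\lambda_4(s)^2}{\|s\|^3}+\frac{B^6t^{-1/6}}{Z^3}\sum_{\|s\|\ll Z}\frac1{\|s\|^3}\Bigr).
\end{equation}

\smallskip
\emph{Step 4: the sum over sublattices.} By Lemma \ref{l:count}, the second sum in \eqref{e:twosums} is $O(t^\eps Z^3)$. In the first, consider a dyadic range $\|s\|\asymp P$, where $H^{-1/2}\ll P\ll Z$. Attach to $s$ a shortest nonzero vector $s'\in\Lambda_3(s)$. By \eqref{e:minima}, $\|s'\|\ll P^{1/2}$ and $\lambda_4(s)\asymp P/\|s'\|$. Since $s\in\Lambda_2(s')$, the bound \eqref{e:plane} shows that the number of $s$ attached to a given $s'$ is
\[
\ll\|s'\|^{-2}(P+P^{1/2}H)^4\ll P^2Z^2\|s'\|^{-2}.
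\]
By Lemma \ref{l:count}, the dyadic range contributes
\[
\ll PZ^2\sum_{\|s'\|\ll Z^{1/2}}\|s'\|^{-4}\ll t^\eps PZ^2(Z+H^2)\ll t^\eps Z^4.
\]
Thus \eqref{e:twosums} is $\ll t^\eps B^4(t^{2/3}Z+B^2t^{-1/6})\ll B^4t^{16/17+\eps}$.
\end{proof}

\section{Global Maass forms of minimal type}

\subsection{Setup and a first reduction}\label{s:setup}
We write $A\preceq B$ for $A\ll_\eps(CT)^\eps B$. The case $N=1$ of Theorem \ref{t:main} is in \cite{IS}, so we assume $N>1$. Write $N=\prod p^{n_p}$ and
\[
\pi_\infty=|\cdot|^{it}\sgn^m\boxplus|\cdot|^{-it}\sgn^m,\qquad m\in\{0,1\},\quad t\in[0,\infty)\cup i[0,\tfrac14].
\]
The Hecke eigenvalues satisfy
\begin{equation}\label{e:RSbound}
\sum_{n\le X}|\lambda_\pi(n)|^2\preceq X^{1+\eps}
\end{equation}
by \cite[Prop.~4.6]{HNS}.

We recall from \cite[\S2.3]{HNS} the structure at $p\mid N$. There is a matrix $w_\alpha=\mat01{-\alpha}0$, with $-\alpha\in\Z_p^\times$ a non-square, and a character $\theta_p$ of $\Q_p[w_\alpha]^\times/\Q_p^\times$ of conductor $p^{2n_p}$. It extends to a character $\chi_p$ of $\Q_p^\times K_p$, where $K_p=(\Z_p[w_\alpha]+p^{n_p}M_2(\Z_p))^\times$. The value $\chi_p(1+p^{n_p}X)$ is an additive character evaluated at $\tr(w_\alpha X)$. The representation $\pi_p$ is compactly induced from $\chi_p$, and $\phi_p$ spans the line on which $\Q_p^\times K_p$ acts by $\chi_p$. The index of $K_p$ in $\GL_2(\Z_p)$ is $p^{2n_p}(1-1/p)$.

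By strong approximation, it suffices to bound $\phi(g)$ for
\[
g=g_\infty\prod_{p\mid N}g_p,\qquad g_p\in\GL_2(\Z_p),\qquad g_\infty=\mat yx01,\quad|x|\le\tfrac12,\quad y\ge\tfrac{\sqrt3}2.
\]
In \cite[\S4.3]{HNS}, the Whittaker expansion and H\"older's inequality are shown to give
\[
\phi(g)\preceq N^{-1/4}(y/T)^{3/8}\bigl(T^{1/6}+(NT/y)^{7/8}\bigr)
\]
for $y\preceq N^2T$, while $\phi(g)$ is negligible for larger $y$. (For bounded $T$, the singularity $K_{it}(u)\ll u^{-1/8}$ at $u=0$ is absorbed by applying H\"older's inequality on dyadic blocks.) Hence
\begin{equation}\label{e:whittaker}
\phi(g)\preceq N^{1/2}T^{1/6}+N^{5/8}T^{1/2}y^{-1/2}.
\end{equation}
Theorem \ref{t:main} now follows from the next statement.

\begin{theorem}\label{t:low}
Let $g$ be as above.
\begin{enumerate}
\item If $y\le N^{1/4}T^{1/34}$, then $|\phi(g)|^2\preceq NT^{33/34}$.
\item If $N\le T$ and $y\le T^{1/6}$, then $|\phi(g)|^2\preceq N^{4/3}T^{5/6}$.
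\end{enumerate}
\end{theorem}

Indeed, \eqref{e:whittaker} covers the larger values of $y$ in both cases, and for $N>T$ the first bound of Theorem \ref{t:main} is the smaller one.

\subsection{The lattices attached to a minimal vector}
Put $w_p=g_pw_\alpha g_p^{-1}$. For $N'\mid N$ let
\[
\OO(N')=\{\gamma\in M_2(\Z):\gamma\in\Z_p[w_p]+N'M_2(\Z_p)\text{ for all }p\mid N\},\qquad\OO=\OO(N).
\]
Since $w_p$ has no eigenvector modulo $p$, its off-diagonal entries are units. So for $\gamma=\mat abcd\in\OO(N')$, the entry $c$ determines $a-d$ and $b$ modulo $N'$, these being fixed multiples of $c$. Moreover
\begin{equation}\label{e:disc}
\Delta(\gamma):=(a-d)^2+4bc\equiv\Delta_0c^2\pmod{N'}
\end{equation}
for a fixed $\Delta_0$ coprime to $N$. We put
\begin{equation}\label{e:sharp}
\gamma^\sharp=g_\infty^{-1}\gamma g_\infty=\begin{pmatrix}a-cx&(b+(a-d)x-cx^2)/y\\cy&d+cx\end{pmatrix},
\end{equation}
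so that $\|\gamma^\sharp\|\asymp|a|+|d|+|b|/y+|c|y$.

Let $\mathfrak o=\prod_{p\mid N}\Z_p[w_p]$, and let $u:\OO\to\mathfrak o/N^2\mathfrak o$ be induced by the orthogonal projections $M_2(\Z_p)\to\Z_p[w_p]$ for the quadratic form $\det$. The map $u$ is surjective. The complementary component of $\gamma\in\OO$ is divisible by $N$, so
\[
\det\gamma\equiv\det u(\gamma)\pmod{N^2}.
\]
That component is killed by $X\mapsto\tr(w_pX)$, even after multiplication by an element of $\Z_p[w_p]$. So if $(\det\gamma,N)=1$, then
\[
\chi(\gamma):=\prod_{p\mid N}\overline{\chi_p(g_p^{-1}\gamma g_p)}=\overline{\theta(u(\gamma))},
\]
where $\theta$ is the character of $(\mathfrak o/N^2\mathfrak o)^\times$ obtained from the $\theta_p$.

Let $\mathcal T$ be the group of elements of determinant $1$ in $\mathfrak o/N^2\mathfrak o$. Its order is $N^2\prod_{p\mid N}(1+1/p)$. For $\tau\in\mathcal T$ define
\[
\Lambda^\tau=\{N^{-1}(\gamma_1^\sharp,\gamma_2^\sharp):\gamma_1,\gamma_2\in\OO,\ u(\gamma_1)=\tau u(\gamma_2)\}\subset V.
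\]
The pairs occurring here satisfy $\det\gamma_1\equiv\det\gamma_2\pmod{N^2}$ and form a subgroup of index $N^4\cdot N^4$ in $M_2(\Z)^2$. Thus $\Lambda^\tau$ is unimodular. A pair whose determinants are equal and coprime to $N$ occurs for exactly one $\tau$.

\begin{lemma}\label{l:split}
For any compactly supported function $F$ on $V$,
\[
\sum_{\substack{\gamma_1,\gamma_2\in\OO\\\det\gamma_1=\det\gamma_2\text{ prime to }N}}\chi(\gamma_1)\overline{\chi(\gamma_2)}\,F\bigl(N^{-1}(\gamma_1^\sharp,\gamma_2^\sharp)\bigr)=\sum_{\tau\in\mathcal T}\overline{\theta(\tau)}\sum_{\substack{v\in\Lambda^\tau\\Q(v)=0}}F(v).
\]
\end{lemma}

\begin{proof}
Pairs with determinant prime to $N$ have the same weight on both sides. Suppose that $p\mid(\det\gamma_2,N)$. Then $p\mid u(\gamma_2)$, because $\Q_p[w_p]$ is an unramified field extension. The set of $\tau$ for which the pair occurs is then stable under the subgroup $1+p^{2n_p-1}\Z_pw_p$ of $\mathcal T$. The character $\theta$ is nontrivial on this subgroup, since $\theta_p$ has conductor $p^{2n_p}$ and is trivial on $\Z_p^\times$. So such pairs contribute zero on the right.
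\end{proof}

Put $\kappa=1+y^2/N$, and let $c_0>0$ be a small absolute constant. The use of the divisor bound on traces in the next proof is taken from \cite{KS}.

\begin{lemma}\label{l:heights}
For $1\le P\le c_0N$, the number of $\gamma_1,\gamma_2\in\OO$ with $\det\gamma_1=\det\gamma_2$ and $\|\gamma_j^\sharp\|\le P$ is $O(N^\eps\kappa P^2)$. Moreover,
\[
\sum_{\tau\in\mathcal T}H(\Lambda^\tau)\ll\kappa N^{2+\eps}.
\]
\end{lemma}

\begin{proof}
Let $N'\mid N$ and $0<P\le c_0N'$. We first claim that $\OO(N')$ contains $O(N^\eps P^2)$ such pairs with lower left entries $(c_1,c_2)\ne(0,0)$. We may assume $P\gg y$. There are $O(P/y)$ values of $c$, and each allows $O(1)$ values of $a-d$ and $O(y)$ values of $b$. This gives $O(P)$ triples $(a-d,b,c)$. The determinant condition reads
\[
(\tr\gamma_1)^2-(\tr\gamma_2)^2=\Delta(\gamma_1)-\Delta(\gamma_2).
\]
If the right side is nonzero, the two triples leave $O(N^\eps)$ choices for the traces. If it is zero, there are $O(P)$ choices for the traces, and \eqref{e:disc} gives $N'\mid(c_1-c_2)(c_1+c_2)$. The number of $(c_1,c_2)$ is then
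\[
\ll\sum_{N_1N_2=N'}\Bigl(1+\frac P{yN_1}\Bigr)\Bigl(1+\frac P{yN_2}\Bigr)\ll N^\eps\frac Py.
\]
Say $c_2\ne0$. There are $O(y)$ choices for $(a_1-d_1,a_2-d_2,b_1)$, and these determine $b_2$. This proves the claim.

Now take $N'=N$ and $c_1=c_2=0$. As $c_0$ is small, the congruences force
\begin{equation}\label{e:upper}
\gamma_j=\mat{a_j}{Nb_j'}0{a_j},\qquad a_1=\pm a_2\ll P,\qquad b_j'\ll Py/N.
\end{equation}
There are $O(P(1+Py/N)^2)=O(\kappa P^2)$ such pairs. This proves the first assertion.

For the second, we count vectors of norm at most $c_0$ in the $\Lambda^\tau$. They are isotropic, since $Q$ is integral. So they come from the pairs just considered, with $P=c_0N$. Suppose that a pair occurs for some $\tau$. Let $q$ be the largest divisor of $N^2$ that divides $u(\gamma_1)$, or equivalently $u(\gamma_2)$. Then $\tau$ is determined modulo $N^2/q$, so the pair occurs for $O(N^\eps q)$ values of $\tau$.

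Put $e=(q,N)$. Then $q\le e^2$ and $\gamma_j/e\in\OO(N/e)$. By the claim, pairs with $(c_1,c_2)\ne(0,0)$ contribute $\ll N^\eps\sum_{e\mid N}e^2(N/e)^2\ll N^{2+\eps}$.

For the pairs \eqref{e:upper} we have $q=(a_j,Nb_j',N^2)$, because the projection of $\mat0100$ is a unit multiple of $w_p$. If $a_1\ne0$, we use $q\le(a_1,N^2)$. If $a_1=0$ and $b_j'\ne0$, we use $q=N(b_j',N)$. Each case contributes $O(N^{1+\eps}y^2)$. The zero pair contributes $\#\mathcal T$.
\end{proof}

Let $\mathcal N(B,\delta)$ be the number of pairs in $\OO$ with equal determinants prime to $N$, such that $NB\le\|\gamma_j^\sharp\|\le2NB$ and $\min(1,d(\gamma_j^\sharp))\le\delta$.

\begin{corollary}\label{c:pairs}
For $B>0$ and $0<\delta\le1$,
\[
\mathcal N(B,\delta)\ll N^{2+\eps}(1+B)^\eps\bigl(\delta^4B^6+\kappa\delta B^5+\kappa B^3+\kappa B^2\bigr).
\]
\end{corollary}

\begin{proof}
The count vanishes if $2NB<1$. For $2B\le c_0$, use the first part of Lemma \ref{l:heights}. Otherwise, sum Lemma \ref{l:thin} over $\tau$ and use the second part.
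\end{proof}

\subsection{Generalities on the pre-trace formula}
Let $\mathcal F_m$ be the set of cuspidal representations $\pi'$ of $\PGL_2(\A_\Q)$ that are unramified at $p\nmid N$, satisfy $\pi'_p\simeq\pi_p$ for $p\mid N$, and have a principal series of parity $m$ at infinity. Let $t'$ be the spectral parameter of $\pi'$. Let $\phi'\in\pi'$ be the normalized form of minimal type with $\phi'_p=\phi_p$ for $p\mid N$.

Let $h$ be even, holomorphic and rapidly decreasing in $|\Im r|\le1$. Put $\hat h(\xi)=\frac1{2\pi}\int h(r)e^{ir\xi}dr$. The kernel $k$ with Selberg transform $h$ satisfies \cite[\S1.8]{Iw}
\begin{equation}\label{e:abel}
k(\rho)=\frac{-1}{\sqrt2\pi}\int_\rho^\infty\frac{\hat h'(\xi)\,d\xi}{\sqrt{\cosh\xi-\cosh\rho}},\qquad\hat h(\xi)=\sqrt2\int_{|\xi|}^\infty\frac{k(\rho)\sinh\rho\,d\rho}{\sqrt{\cosh\rho-\cosh\xi}}.
\end{equation}
For $n\ge1$ coprime to $N$, the pre-trace formula reads
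\begin{equation}\label{e:pretrace}
\begin{split}
K_h(n)&:=\sum_{\pi'\in\mathcal F_m}h(t')\lambda_{\pi'}(n)|\phi'(g)|^2\\
&=\frac{c_N}{\sqrt n}\sum_{\gamma\in\OO,\ |\det\gamma|=n}\chi(\gamma)\sgn(\det\gamma)^m\,k(d(\gamma^\sharp)),
\end{split}
\end{equation}
with $0<c_N\ll N^2$. To see this, take the test function $\sgn(\det)^m\,k\circ d$ at infinity and the $n$-th Hecke operator away from $N$. At $p\mid N$, take $\overline{\chi_p}/\mathrm{vol}(K_p)$ on $\Q_p^\times K_p$, extended by zero. By Frobenius reciprocity, this function projects $\pi_p$ onto $\C\phi_p$ and annihilates every other irreducible representation. Since $N>1$, only cusp forms contribute.

\begin{lemma}\label{l:kernel}
Let $0\le A\le2$. If $h$ is even and holomorphic in $|\Im r|\le A$, and satisfies $|h(r)|\le(1+||\Re r|-T|)^{-3}$ there, then
\[
k(\rho)\ll T(1+T\sinh\rho)^{-1/2}e^{-A\rho}.
\]
\end{lemma}

\begin{proof}
Spherical inversion gives $k(\rho)\ll\int|h(r)r|\,dr\ll T$, which suffices for $\rho\le1/T$. Shifting the contour gives $\hat h(\xi)\ll e^{-A\xi}$ and $\hat h'(\xi)\ll Te^{-A\xi}$. Split the first integral in \eqref{e:abel} at $\rho+1/T$, and integrate by parts in the upper range. Since $\cosh\xi-\cosh\rho\ge(\xi-\rho)\sinh\rho$, each part is $O((T/\sinh\rho)^{1/2}e^{-A\rho})$.
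\end{proof}

Our main argument does not need $h\ge0$. This allows us to support $k$ where Lemma \ref{l:regular} applies. Fix a nonzero, non-negative $w\in C_c^\infty((r_0,r_0+1))$.

\begin{lemma}\label{l:test}
Let $t$ be real and sufficiently large, and put $k(\rho)=T^{1/2}w(\rho)e^{it\rho}$. Then $h$ is entire,
\begin{equation}\label{e:hbounds}
|h(t)|\gg1,\quad\text{and}\quad h(r)\ll_j(1+||\Re r|-T|)^{-j}\quad\text{for }|\Im r|\le2,\ j\ge0.
\end{equation}
\end{lemma}

\begin{proof}
We use the second formula in \eqref{e:abel}. For $|\xi|\le2$ the amplitude is smooth, so $\hat h$ and its derivatives are $O_j(t^{-j})$. For $\xi\ge1$, the substitution $\rho=\xi+z$ gives
\[
e^{-it\xi}\hat h(\xi)=T^{1/2}\int_0^\infty e^{itz}z^{-1/2}b(\xi,z)\,dz.
\]
Here $b$ is a fixed smooth function that vanishes for $\xi+z\ge r_0+1$, and $b(\xi,0)=w(\xi)\sqrt{2\sinh\xi}$. The right side has bounded derivatives in $\xi$, and equals $\sqrt\pi e^{i\pi/4}b(\xi,0)+O(t^{-1})$. Thus $\hat h(\xi)=e^{it\xi}G(\xi)+e^{-it\xi}G(-\xi)$, where $G$ has bounded support and bounded derivatives, and $|\int G|\gg1$. Fourier inversion gives \eqref{e:hbounds}.
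\end{proof}

\subsection{Proof of the first bound}
Assume $y\le N^{1/4}T^{1/34}$, so that $\kappa\ll T^{1/17}$. For large $T$, take $h$ and $k$ from Lemma \ref{l:test}. For bounded $T$, take a fixed smooth kernel $k\ge0$ supported so close to $0$ that $h(t)\gg1$. In both cases \eqref{e:hbounds} holds.

\smallskip
\emph{Step 1: isolating $\pi$.} For $\pi'\in\mathcal F_m$ and $p\mid N$, the pair $\pi_p\times\pi'_p$ has Euler factor $(1-p^{-2s})^{-1}$ \cite[\S1]{GJ} and conductor $p^{4n_p}$ \cite[Theorem 3.5]{HNS}. Hence the finite Rankin--Selberg $L$-function is
\[
L(s)=L(s,\pi\times\pi')=\zeta(2s)\sum_{(n,N)=1}\lambda_\pi(n)\lambda_{\pi'}(n)n^{-s}.
\]
It is entire unless $\pi'=\pi$. In that case its only pole is a simple one at $s=1$, with residue $L(1,\pi,\mathrm{Ad})\gg(CT)^{-\eps}$ \cite{HL}. The functional equation is
\[
L(1-s)=\varepsilon N^{4s-2}R(s,t')L(s),\qquad R(s,r)=\prod_{z=s\pm it\pm ir}2(2\pi)^{-z}\cos(\pi z/2)\Gamma(z).
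\]
The factor $\varepsilon$ has modulus one. It does not depend on $\pi'$, because the ramified components and the parity are fixed in $\mathcal F_m$.

Fix $U=U_0^2$ with $U_0\in C_c^\infty((1,2))$ real and $\int U=1$, and let $\widetilde U$ be its Mellin transform. Put
\[
B_0=T^{26/51},\qquad B_1=T/B_0=T^{25/51},\qquad h_s(r)=h(r)R(s,r)T^{1-2s}.
\]
In $\frac1{2\pi i}\int_{(2)}\widetilde U(s)(NB_0)^{2s-2}L(s)\,ds$, move the contour to $\Re s=-1$ and apply the functional equation. Multiply by $h(t')|\phi'(g)|^2$ and sum over $\pi'$; everything converges absolutely. This gives
\begin{equation}\label{e:afe}
h(t)L(1,\pi,\mathrm{Ad})|\phi(g)|^2=\mathcal S_0-\mathcal S_1,
\end{equation}
where, with $n$ always coprime to $N$,
\begin{align*}
\mathcal S_0&=\frac1{(NB_0)^2}\sum_{\ell,n\ge1}U\Bigl(\frac{\ell^2n}{(NB_0)^2}\Bigr)\lambda_\pi(n)K_h(n),\\
\mathcal S_1&=\frac\varepsilon{N^2T}\,\frac1{2\pi i}\int_{(2)}\widetilde U(1-s)\zeta(2s)\sum_{n\ge1}\Bigl(\frac{(NB_1)^2}n\Bigr)^s\lambda_\pi(n)K_{h_s}(n)\,ds.
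\end{align*}

\smallskip
\emph{Step 2: the sum $\mathcal S_0$.} Insert \eqref{e:pretrace}, and apply Cauchy--Schwarz and \eqref{e:RSbound}. We obtain
\[
\mathcal S_0\preceq\frac{T^{1/2}}{B_0^2}\sum_{\ell\ll NB_0}\Sigma(B_0/\ell)^{1/2},
\]
where
\[
\Sigma(B)=\frac1T\sum_{n\in\Z,\ (n,N)=1}U\Bigl(\frac{|n|}{(NB)^2}\Bigr)\Bigl|\sum_{\gamma\in\OO,\ \det\gamma=n}\chi(\gamma)k(d(\gamma^\sharp))\Bigr|^2.
\]
Only matrices with $\|\gamma^\sharp\|\asymp NB$ occur. If $B\ll1$, Corollary \ref{c:pairs} gives $\Sigma(B)\preceq\kappa N^2B^2$. This covers all $B$ when $T$ is bounded.

Suppose that $T$ is large and $1\le B\le B_0$. Open the square and apply Lemma \ref{l:split}. With $W(\gamma_1,\gamma_2)=\prod_jU_0(|\det\gamma_j|)w(d(\gamma_j))$, we get
\[
\Sigma(B)=\sum_{\tau\in\mathcal T}\overline{\theta(\tau)}\sum_{v\in\Lambda^\tau,\ Q(v)=0}W(v/B)e^{it\Psi(v)}.
\]
By Lemma \ref{l:regular}, Proposition \ref{p:main} applies to the inner sum. Together with Lemma \ref{l:heights}, it gives
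\[
\Sigma(B)\preceq B^4T^{16/17}N^2(1+\kappa T^{-1/17})\preceq N^2B^4T^{16/17}.
\]
In all cases $\Sigma(B)\preceq N^2B^2B_0^2T^{16/17}$. Therefore
\[
\mathcal S_0\preceq NT^{\frac12+\frac8{17}}=NT^{33/34}.
\]

\smallskip
\emph{Step 3: the sum $\mathcal S_1$.} Let $\beta=\Re s\in(\frac12,2]$ and $|\Im r|\le\beta-\frac12$. Each $z$ in the definition of $R$ has $\Re z\ge\frac14$. So $R$ is holomorphic there, and by Stirling's formula each factor is $O((1+|z|)^{\Re z-1/2})$.

Assume by symmetry that $\Re r\ge0$, and put $E=(1+|s|)(1+|\Re r-T|)$. The two numbers $z=s\pm i(t-r)$ are $O(E)$. The two numbers $z=s\pm i(t+r)$ satisfy $T/E\ll1+|z|\ll TE$, and their real parts add up to $2\beta$. Hence $R(s,r)\ll T^{2\beta-1}E^{O(1)}$. By \eqref{e:hbounds} and Lemma \ref{l:kernel}, the kernel $k_s$ attached to $h_s$ is holomorphic in $s$ and satisfies
\[
k_s(\rho)\ll(1+|s|)^{O(1)}\,T\,(1+T\min(1,\rho))^{-1/2}e^{-\beta\rho}.
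\]

Insert \eqref{e:pretrace} into $\mathcal S_1$ on the line $\Re s=2$. For each $\gamma$ with $\|\gamma^\sharp\|\le NB_1$, move the contour to $\Re s=\frac12+\eps$. Since $|\det\gamma|\,e^{d(\gamma^\sharp)}\asymp\|\gamma^\sharp\|^2\gg1$, we find
\[
\mathcal S_1\preceq\sum_{\substack{\gamma\in\OO\\(\det\gamma,N)=1}}\frac{|\lambda_\pi(|\det\gamma|)|}{|\det\gamma|^{1/2}}\cdot\frac{\min\bigl(NB_1/\|\gamma^\sharp\|,\ (NB_1/\|\gamma^\sharp\|)^4\bigr)}{(1+T\min(1,d(\gamma^\sharp)))^{1/2}}.
\]
Split dyadically according to the sizes $B$ of $\|\gamma^\sharp\|/N$ and $\delta$ of $\max(1/T,\min(1,d(\gamma^\sharp)))$. By Cauchy--Schwarz in the determinant and \eqref{e:RSbound},
\[
\mathcal S_1\preceq\sum_{B\gg1/N}\ \sum_{1/T\le\delta\le1}(1+B)^\eps\min\Bigl(\frac{B_1}B,\frac{B_1^4}{B^4}\Bigr)\Bigl(\frac{\mathcal N(B,\delta)}{T\delta}\Bigr)^{1/2}.
\]
Corollary \ref{c:pairs} gives
\[
\frac{\mathcal N(B,\delta)}{T\delta}\preceq(1+B)^\eps N^2\Bigl(\frac{B^6+\kappa B^5}T+\kappa B^3+\kappa B^2\Bigr).
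\]
After taking square roots, the exponents of $B$ lie between $1$ and $3$. The sum is thus controlled by the term $B\asymp B_1$, and
\[
\mathcal S_1\preceq N\bigl(T^{99/51}+T^{77/51}+T^{78/51}\bigr)^{1/2}\ll NT^{33/34}.
\]
By \eqref{e:afe}, this proves part (1) of Theorem \ref{t:low}.

\subsection{Proof of the second bound}
Here we follow \cite{IS,Te,Sa}. Assume $N\le T$ and $y\le T^{1/6}$; in particular $t$ is real. Let $h_0$ be the Fourier transform of a real even function in $C_c^\infty(\R)$, with $h_0\ge0$ on $\R$ and $h_0(0)=1$. Put $h(r)=(h_0(r-t)+h_0(r+t))^2$. Then $h\ge0$ on $\R\cup i\R$ and $h(t)\ge1$. The kernel $k$ has bounded support and satisfies Lemma \ref{l:kernel}. We add \eqref{e:pretrace} for $m=0$ and $m=1$, which leaves only positive determinants.

Let $L=10N^{2/3}T^{1/6}$, and let $\ell,\ell'$ run over the primes in $[L,2L]$ not dividing $N$. Consider the amplifier
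\[
\sum_{j=1}^2\Bigl|\sum_\ell\sgn(\lambda_\pi(\ell^j))\lambda_{\pi'}(\ell^j)\Bigr|^2=\sum_nx_n\lambda_{\pi'}(n).
\]
It is $\gg L^{2-\eps}$ at $\pi'=\pi$, since $\lambda_\pi(\ell)^2-\lambda_\pi(\ell^2)=1$. We have $x_1\ll L$, and $x_n\ll1$ for $n=\ell\ell'$ or $n=(\ell\ell')^2$; all other $x_n$ vanish. Let $\mathcal M_j(\delta)$, for $j=0,1,2$, be the number of $\gamma\in\OO$ with $d(\gamma^\sharp)\le\delta$ and determinant of the form $(\ell\ell')^j$. By positivity,
\begin{equation}\label{e:amp}
|\phi(g)|^2\preceq\frac{N^2}{L^2}\max_{1/T\le\delta\ll1}\Bigl(\frac T\delta\Bigr)^{1/2}\Bigl(L\mathcal M_0(\delta)+\frac{\mathcal M_1(\delta)}L+\frac{\mathcal M_2(\delta)}{L^2}\Bigr).
\end{equation}

Put $P=L^j$. By \eqref{e:sharp}, a matrix counted by $\mathcal M_j$ satisfies
\[
c\ll P/y,\qquad a-d-2cx\ll\delta P,\qquad b+(a-d)x-cx^2+cy^2\ll\delta Py.
\]
In view of the congruences defining $\OO$, the number of triples $(a-d,b,c)$ is
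\[
\ll(1+P/y)(1+\delta P/N)(1+\delta Py/N).
\]
The trace is $O(P)$ and $y\le L$. So $\mathcal M_0\ll1+\delta y$ and $\mathcal M_1\ll L^2(1+\delta L/N)^2$.

For $j=2$ we have $(\tr\gamma)^2-(2\ell\ell')^2=\Delta(\gamma)$. If $\Delta(\gamma)\ne0$, each triple leaves $O(L^\eps)$ values of the trace. If $\Delta(\gamma)=0$, then $\gamma\mp\ell\ell'$ is a nilpotent element of $\OO$. Its image under $u$ has determinant zero modulo $N^2$, so it is divisible by $N$. Thus
\[
\gamma=\pm\ell\ell'+Ne\mat{-rs}{r^2}{-s^2}{rs},\qquad(r,s)=1,\qquad|e|\,\frac{|s(x+iy)-r|^2}y\ll\frac{\delta L^2}N.
\]
The second summand takes $\preceq1+\delta L^2y/N$ values. Hence
\[
\mathcal M_2\preceq L^2(1+\delta L^2/N)^2+\delta L^4y/N.
\]
Inserting these bounds into \eqref{e:amp} gives
\[
|\phi(g)|^2\preceq N^2T/L+T^{1/2}L^2+NT^{1/2}y\ll N^{4/3}T^{5/6}.
\]
This proves part (2) of Theorem \ref{t:low}, and with it Theorem \ref{t:main}.

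\begin{thebibliography}{99}

\bibitem{AT} E.~Assing and R.~Toma. The orbit method in number theory through the sup-norm problem for $\GL(2)$. arXiv:2503.06224.

\bibitem{BHMM} V.~Blomer, G.~Harcos, P.~Maga, and D.~Mili\'cevi\'c. Beyond the spherical sup-norm problem. \emph{J. Math. Pures Appl.} 168 (2022).

\bibitem{Bo} A.~Borel. \emph{Introduction aux groupes arithm\'etiques}. Hermann, 1969.

\bibitem{Ch} C.~Chevalley. \emph{The algebraic theory of spinors}. Columbia University Press, 1954.

\bibitem{GJ} S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $\GL(2)$ and $\GL(3)$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 471--542.

\bibitem{HB} D.~R. Heath-Brown. Cubic forms in 14 variables. \emph{Invent. Math.} 170 (2007), 199--230.

\bibitem{HL} J.~Hoffstein and P.~Lockhart. Coefficients of Maass forms and the Siegel zero. \emph{Ann. of Math.} 140 (1994), 161--181.

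\bibitem{HNS} Y.~Hu, P.~D. Nelson, and A.~Saha. Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type. \emph{Comment. Math. Helv.} 94 (2019), 767--801; arXiv:1709.10362.

\bibitem{Iw} H.~Iwaniec. \emph{Spectral methods of automorphic forms}, 2nd ed. American Mathematical Society, 2002.

\bibitem{IS} H.~Iwaniec and P.~Sarnak. $L^\infty$ norms of eigenfunctions of arithmetic surfaces. \emph{Ann. of Math.} 141 (1995), 301--320.

\bibitem{KNS} I.~Khayutin, P.~D. Nelson, and R.~S. Steiner. Theta functions, fourth moments of eigenforms and the sup-norm problem II. \emph{Forum Math. Pi} 12 (2024), e11.

\bibitem{KS} I.~Khayutin and R.~S. Steiner. Theta functions, fourth moments of eigenforms, and the sup-norm problem I. arXiv:2009.07194.

\bibitem{RM} S.~L. Rydin Myerson. Systems of cubic forms in many variables. \emph{J. Reine Angew. Math.} 757 (2019), 309--328.

\bibitem{Sa} A.~Saha. Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces. \emph{Math. Ann.} 376 (2020), 609--644.

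\bibitem{Se} J.-P. Serre. \emph{A course in arithmetic}. Springer, 1973.

\bibitem{Ste} R.~Steinberg. \emph{Lectures on Chevalley groups}. Yale University, 1968.

\bibitem{St1} R.~S. Steiner. Sup-norm of Hecke--Laplace eigenforms on $S^3$. \emph{Math. Ann.} 377 (2020), 543--553.

\bibitem{St3} R.~S. Steiner. Theta functions, fourth moments of eigenforms, and the sup-norm problem III. arXiv:2311.16255.

\bibitem{Te} N.~Templier. Hybrid sup-norm bounds for Hecke--Maass cusp forms. \emph{J. Eur. Math. Soc.} 17 (2015), 2069--2082.

\end{thebibliography}

\end{document}
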